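\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cZ{\mathcal{Z}}
\def\rad{\mathrm{rad}}
\def\Gal{\mathrm{Gal}}
\def\SL{\mathrm{SL}}

\begin{document}

\title[Twisted $L$-values in the cyclotomic $\widehat{\mathbb{Z}}$-extension]{Non-vanishing of twisted $L$-values in the cyclotomic $\widehat{\mathbb{Z}}$-extension}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $E$ be an elliptic curve over $\QQ$, and let $K_n$ be the layer of degree $n$ of the cyclotomic $\widehat{\ZZ}$-extension of $\QQ$. The points of $E$ over this extension are conjectured to form a finitely generated group. We obtain partial results toward this conjecture in which infinitely many primes ramify. If $L(E,1)\neq0$, we prove that $L(E/K_n,1)\neq 0$ for a set of integers $n$ of positive density, and that $E$ acquires no new points in the compositum of the cyclotomic $\ZZ_p$-extensions for a suitable infinite set of primes $p$. For a curve of any rank, we prove that the central values twisted by the faithful characters of $\Gal(K_n/\QQ)$ are nonzero for a proportion $1-O(a^{-1/6})$ of the multiples $n$ of $\ell^a$, where $\ell$ is any fixed prime. The conjecture itself is not settled here.
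\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For a prime $p$, the cyclotomic $\ZZ_p$-extension of $\QQ$ is the unique subfield of $\QQ(\mu_{p^\infty})$ whose Galois group over $\QQ$ is $\ZZ_p$. For a set $S$ of primes, let $K_S$ be the compositum of these fields over $p\in S$. When $S$ consists of all primes, $K_S$ is called the {\it cyclotomic $\widehat{\ZZ}$-extension}. It has exactly one subfield $K_n$ of each degree $n$. This field is real and cyclic, and its conductor is
\begin{equation}\label{conductor}
q(n):=\begin{cases} n\,\rad(n) & \text{if $n$ is odd},\\ 2n\,\rad(n) & \text{if $n$ is even},\end{cases}
\end{equation}
where $\rad(n)$ is the product of the primes dividing $n$.

Let $E$ be an elliptic curve over $\QQ$ of conductor $N$, with $L$-function $L(E,s)=\sum a_m m^{-s}$. For a primitive Dirichlet character $\chi$, put $L(E,\chi,s):=\sum \chi(m)a_m m^{-s}$. If $S$ is finite, Rohrlich \cite{Roh1, Roh2} showed that $L(E,\chi,1)\neq0$ for all but finitely many $\chi$ unramified outside $S$ and infinity. Kato \cite{Kat} deduced that $E(K_S)$ is then finitely generated, as Mazur \cite{Maz} had predicted for a single prime.

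Coates \cite{Coa} raised the corresponding problem for the whole cyclotomic $\widehat{\ZZ}$-extension. Finite generation over this field is also a case of a conjecture of Mazur and Rubin \cite{MR}, which concerns all real abelian fields with finitely many subfields of degree $2$, $3$, or $5$. Rohrlich's proof averages over the Galois conjugates of $\chi$, and it needs the order of $\chi$ to be close to its conductor. For a prime conductor $q$, for example, Chinta \cite{Chi} reached the characters of order at least $q^{7/8+\epsilon}$. By (\ref{conductor}), the order is only $q^{1/2+o(1)}$ for a typical layer $K_n$. We know of no earlier non-vanishing theorem that covers a positive proportion of the layers, and of no earlier example in which $E(K_S)$ is finitely generated and $S$ is infinite.

Here we prove results of both kinds, by adjoining the prime factors of $n$ one at a time in increasing order. Let $X_n$ be the set of primitive Dirichlet characters given by the faithful characters of $\Gal(K_n/\QQ)$. The values $L(E,\chi,1)$ for $\chi\in X_n$ are either all zero or all nonzero (see Section \ref{review}). We set
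\[
\cZ:=\{n\geq1\ |\ L(E,\chi,1)=0\ \text{for}\ \chi\in X_n\}.
\]
One expects $\cZ$ to be finite, and this would imply the conjecture. Note that $L(E/K_n,1)\neq0$ if and only if no divisor of $n$ lies in $\cZ$. Our first theorem bounds the density of the exceptional layers.

\begin{thm}\label{density}
Let $E$ be an elliptic curve over $\QQ$.
\begin{enumerate}
\item If $L(E,1)\neq0$, then the set of $n$ with $L(E/K_n,1)\neq0$ has a positive natural density. Among the integers with no prime factor $\leq z$, where $z\geq2$, it has relative lower density $1-O_E\left((\log z)^{-1/5}\right)$.
\item Without any assumption on $L(E,1)$, for every prime $\ell$, every integer $a\geq1$, and every $x\geq1$, we have
\[
\#\{k\leq x\ |\ \ell^ak\in\cZ\}\ll_{E,\ell} a^{-1/6}\,x.
\]
In particular, the complement of $\cZ$ has positive lower density.
\end{enumerate}
\end{thm}

\begin{rmk}
A twist by a character of $p$-power order is congruent, modulo the primes above $p$, to a multiple of the untwisted value. This is classical (see \cite{MTT}). Fearnley, Kisilevsky, and Kuwata \cite{FKK} applied it to non-vanishing for characters of prime order, and Kriz and Nordentoft \cite{KN} developed it to reach composite orders. In those works the order is fixed and the conductor is chosen freely, whereas in $X_n$ the order determines the conductor. Comparing the size of an algebraic $L$-value with its divisibility by $p$ is the method used to bound $\mu$-invariants by Chakravarthy \cite{Cha} and by Geng and Zhai \cite{GZ}. Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} apply it to norms, as we do. Our contribution is to iterate the two steps through all prime factors of $n$ and to show that the accumulated losses are summable.
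\end{rmk}

Kato's theorem converts the first assertion into a statement about points.

\begin{cor}\label{points}
Suppose that $L(E,1)\neq0$. For a set of integers $n$ of positive lower density, $E(K_n)=E(\QQ)$ and the Tate--Shafarevich group of $E$ over $K_n$ is finite.
\end{cor}

The second theorem treats all layers of $K_S$ at once, for certain infinite sets $S$. For a set $S_0$ of primes, the {\it $S_0$-part} of $n$ is the largest divisor of $n$ whose prime factors lie in $S_0$.

\begin{thm}\label{tower}
There is a constant $C$, depending only on $E$, with the following property. Let $S_0$ be a finite set of primes, possibly empty, and let $p_1,p_2,\ldots$ be primes of good ordinary reduction for $E$. Write $R_k$ for the product of the primes in $S_0\cup\{p_1,\ldots,p_{k-1}\}$. Assume that, for every $k\geq1$,
\begin{enumerate}
\item[(a)] $p_k\geq\max(C,R_k^4)$, and
\item[(b)] the order of $a_{p_k}$ in $(\ZZ/p_k\ZZ)^\times$ has a prime factor which does not divide $R_k$.
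\end{enumerate}
Let $S:=S_0\cup\{p_1,p_2,\ldots\}$. If all prime factors of $n$ lie in $S$ and the $S_0$-part of $n$ is not in $\cZ$, then $n\notin\cZ$.

Infinite sequences satisfying these assumptions exist for every $E$ and $S_0$. If $L(E,1)\neq0$ and $S_0$ is empty, then
\[
E(K_S)=E(\QQ).
\]
\end{thm}

\begin{rmk}
These results fall short of the conjecture in two respects. The sets $S$ in Theorem \ref{tower} are very thin. Also, the induction has to start from a layer outside $\cZ$. When $L(E,1)=0$, it therefore gives no information on the layers of square-free degree, and we do not obtain finite generation of $E(K_S)$ for any infinite $S$.
\end{rmk}

Section \ref{review} collects the facts on modular symbols and the theorems of Kato, Ribet, and Serre that we use. In Section \ref{congruence}, we show that a layer outside $\cZ$ can enter $\cZ$ through only a few primes. Section \ref{analytic} contains a uniform version of Rohrlich's theorem. Theorem \ref{density} and Corollary \ref{points} are proved in Section \ref{proof1}. In Section \ref{content}, we bound the rational primes that divide an algebraic $L$-value, and Section \ref{proof2} uses this bound to prove Theorem \ref{tower}. Implied constants may depend on $E$ throughout.

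\section{Modular symbols and twisted $L$-values}\label{review}

This section fixes notation and records known results. We write $e(z):=e^{2\pi iz}$ and $\zeta_n:=e(1/n)$. The largest prime factor of $n$ is denoted by $P(n)$, with $P(1):=1$.

\subsection{Modular symbols}
Let $f(z)=\sum_{m\geq1}a_me(mz)$ be the newform of weight $2$ on $\Gamma_0(N)$ attached to $E$. Its Eichler integral
\[
F(z):=2\pi i\int_{i\infty}^zf(w)\,dw=\sum_{m\geq1}\frac{a_m}{m}e(mz)
\]
has a limit $F(r):=\lim_{y\to0^+}F(r+iy)$ at each $r\in\QQ$. By the Manin--Drinfeld theorem \cite{Man, Dri}, there is a real number $\Omega>0$ such that
\[
[r]:=\frac{F(r)+F(-r)}{2\Omega}
\]
is an integer for every $r\in\QQ$. The continued fraction of $a/q$ expresses $F(a/q)$ as a sum of $O(\log 2q)$ terms taken from a fixed finite set \cite[\S1]{Man}. Hence
\begin{equation}\label{logbound}
[a/q]\ll\log 2q.
\end{equation}
For a prime $p\nmid N$, the Hecke relation for $f$ gives
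\begin{equation}\label{hecke}
a_p[r]=[pr]+\sum_{j=0}^{p-1}\left[\frac{r+j}{p}\right].
\end{equation}

Let $\chi$ be an even primitive character modulo $q$, with Gauss sum $\tau(\chi)$. Birch's formula \cite[I.8]{MTT} states that
\begin{equation}\label{birch}
\Lambda(\chi):=\sum_{a\in(\ZZ/q\ZZ)^\times}\chi(a)\left[\frac aq\right]
=\frac1\Omega\sum_{a\in(\ZZ/q\ZZ)^\times}\chi(a)F\left(\frac aq\right)
=\frac{\tau(\chi)L(E,\bar\chi,1)}{\Omega}.
\end{equation}

\subsection{Characters of the layers}
The set $X_n$ is a single Galois orbit of $\varphi(n)$ even characters of order $n$ and conductor $q(n)$. For $\chi\in X_n$, the number $\Lambda(\chi)$ lies in $\ZZ[\zeta_n]$, and $\Lambda(\chi)^\sigma=\Lambda(\chi^\sigma)$ for $\sigma\in\Gal(\QQ(\zeta_n)/\QQ)$. Thus $L(E,\chi,1)$ vanishes for one $\chi\in X_n$ if and only if it vanishes for all of them.

If $m$ and $n$ are coprime, then $X_{mn}=\{\psi\xi\ |\ \psi\in X_m,\ \xi\in X_n\}$. For an odd prime $\ell$, a character in $X_{\ell^j}$ is trivial at an integer $b$ prime to $\ell$ exactly when $b^{\ell-1}\equiv1\pmod{\ell^{j+1}}$. For $\ell=2$, the condition is $b\equiv\pm1\pmod{2^{j+2}}$.

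The function $L(E/K_n,s)$ is the product of $L(E,\chi,s)$ over $d\mid n$ and $\chi\in X_d$, up to finitely many Euler factors which are finite and nonzero at $s=1$.

\subsection{Theorems of Kato, Ribet, and Serre}

\begin{thm}\label{kato}
\begin{enumerate}
\item {\rm(Kato \cite[Corollary 14.3]{Kat})} Let $K$ be a finite abelian extension of $\QQ$ such that $L(E,\chi,1)\neq0$ for every character $\chi$ of $\Gal(K/\QQ)$. Then $E(K)$ and the Tate--Shafarevich group of $E$ over $K$ are finite.
\item {\rm(Ribet \cite{Rib})} The torsion subgroup of $E(\QQ^{\mathrm{ab}})$ is finite.
\item {\rm(Serre \cite[Th\'eor\`eme 20]{Ser})} If $E$ has no complex multiplication, $h\in\ZZ$, and $\epsilon>0$, then the number of primes $p\leq x$ with $a_p=h$ is $O_{h,\epsilon}\left(x(\log x)^{-5/4+\epsilon}\right)$.
\end{enumerate}
\end{thm}

Let $d_E$ be the degree of the number field generated by the torsion points in $E(\QQ^{\mathrm{ab}})$. If every prime factor of $n$ exceeds $d_E$, then this field meets $K_n$ in $\QQ$. For such $n$, parts (1) and (2) give the implication
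\begin{equation}\label{nonew}
L(E/K_n,1)\neq0\quad\Longrightarrow\quad E(K_n)=E(\QQ).
\end{equation}
Part (3) enters through the next lemma.

\begin{lem}\label{smallorder}
For a fixed integer $t\geq1$, the number of primes $p\leq x$ with $a_p^t\equiv1\pmod p$ is $O_t\left(x(\log x)^{-6/5}\right)$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{smallorder}]
If $a_p\neq\pm1$, then $p$ divides the nonzero integer $h^t-1$ for some $h$ with $|h|\leq2\sqrt x$. This accounts for $O_t(\sqrt x\log x)$ primes. If $E$ has no complex multiplication, the primes with $a_p=\pm1$ are covered by Theorem \ref{kato} (3). If $E$ has complex multiplication by $\QQ(\sqrt{-D})$ with $D$ square-free, then $a_p=\pm1$ at a good prime forces $4p-1=Dy^2$ with $y\in\ZZ$. There are $O(\sqrt x)$ such primes.
\end{proof}

Let $\cA$ be the set of primes $p$ such that $p\mid 2N$ or $a_p^{12}\equiv1\pmod p$. Partial summation yields
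\begin{equation}\label{tail}
\sum_{p\in\cA,\ p>z}\frac1p\ll(\log z)^{-1/5}\qquad(z\geq2).
\end{equation}

\section{Congruences between layers}\label{congruence}

For $m\notin\cZ$, define
\[
\cD(m):=\{p\ \text{prime}\ |\ p\notin\cA,\ p\nmid m,\ mp\in\cZ\}.
\]
The aim of this section is the following bound.

\begin{thm}\label{few}
For every $m\notin\cZ$, the set $\cD(m)$ is finite, and $\#\cD(m)\ll\log 2m$.
\end{thm}

\subsection{Adjoining one prime}
We first compare the layers of degrees $m$ and $mp^e$.

\begin{lem}\label{cong}
Let $p\nmid 2mN$ be a prime, let $e\geq1$, and suppose that $mp^e\in\cZ$. Then, for every $\psi\in X_m$ and every prime ideal $\mathfrak p$ of $\ZZ[\zeta_m]$ above $p$,
\[
a_p^{e-1}\left(a_p-\psi(p)\right)\left(a_p-\bar\psi(p)\right)\Lambda(\psi)\in\mathfrak p.
\]
Here $a_p^{e-1}$ means $1$ when $e=1$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{cong}]
Let $M:=q(m)$. For $j\geq0$, put
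\[
T_j:=\sum_{b\in(\ZZ/Mp^j\ZZ)^\times}\psi(b)\left[\frac{b}{Mp^j}\right],
\]
so that $T_0=\Lambda(\psi)$. We apply (\ref{hecke}) to $r=b/(Mp^j)$, multiply by $\psi(b)$, and sum over the units $b$. When $j=0$, the terms $[pr]$ contribute $\bar\psi(p)T_0$. In the remaining sum, the numerators divisible by $p$ contribute $\psi(p)T_0$, and the others contribute $T_1$. When $j\geq1$, all numerators are units, and the terms $[pr]$ contribute $\frac{\varphi(p^j)}{\varphi(p^{j-1})}T_{j-1}$. Therefore
\begin{align*}
T_1&=\left(a_p-\psi(p)-\bar\psi(p)\right)T_0,\\
T_2&=a_pT_1-(p-1)T_0,\\
T_{j+1}&=a_pT_j-pT_{j-1}\qquad(j\geq2).
\end{align*}
It follows that
\[
T_{e+1}\equiv a_p^{e-1}\left(a_p-\psi(p)\right)\left(a_p-\bar\psi(p)\right)T_0\pmod p.
\]

Now take $\xi\in X_{p^e}$ and a prime ideal $\mathfrak P$ of $\ZZ[\zeta_{mp^e}]$ above $\mathfrak p$. The character $\psi\xi\in X_{mp^e}$ has conductor $Mp^{e+1}$, and the nonzero values of $\xi$ are congruent to $1$ modulo $\mathfrak P$. Hence $T_{e+1}\equiv\Lambda(\psi\xi)=0\pmod{\mathfrak P}$.
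\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{few}]
Since $m\notin\cZ$, the norm
\[
\mathcal N:=\prod_{\psi\in X_m}\Lambda(\psi)
\]
is a nonzero integer. By (\ref{logbound}) and $q(m)\leq2m^2$, we have $|\Lambda(\psi)|\leq c\,m^3$ for a constant $c$ depending only on $E$. Thus $|\mathcal N|\leq(c\,m^3)^{\varphi(m)}$.

Let $p\in\cD(m)$, and fix one prime ideal $\mathfrak p$ of $\ZZ[\zeta_m]$ above $p$. As $\psi$ runs over $X_m$, the value $\psi(p)$ runs equally often over the primitive $t$-th roots of unity, for some divisor $t$ of $m$. The $m$-th roots of unity are distinct modulo $\mathfrak p$, because $p\nmid m$.

We claim that
\begin{equation}\label{euler}
\left(a_p-\psi(p)\right)\left(a_p-\bar\psi(p)\right)\in\mathfrak p
\end{equation}
holds for at most half of the characters $\psi$. Indeed, (\ref{euler}) implies $a_p^t\equiv1\pmod p$, so it never holds if $t\mid12$, since $p\notin\cA$. If $t\nmid12$, then $\varphi(t)\geq4$, and (\ref{euler}) holds for at most two of the $\varphi(t)$ values of $\psi(p)$.

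By Lemma \ref{cong} with $e=1$, at least $\varphi(m)/2$ of the factors of $\mathcal N$ lie in $\mathfrak p$. As $p$ is unramified in $\ZZ[\zeta_m]$, the exponent of $p$ in $\mathcal N$ is at least $\varphi(m)/2$. This holds for every $p\in\cD(m)$, and so
\[
\prod_{p\in\cD(m)}p\leq|\mathcal N|^{2/\varphi(m)}\leq c^2m^6.
\]
Taking logarithms gives the theorem.
\end{proof}

\subsection{Summing over the layers}
For an integer $g\geq1$ and a real number $z\geq2$, let $\cB(g,z)$ consist of the following integers:
\begin{enumerate}
\item[(i)] the squares of the primes $p>z$,
\item[(ii)] the primes $p\in\cA$ with $p>z$,
\item[(iii)] the products $mp$ with $gm\notin\cZ$, $p\in\cD(gm)$, and $p>\max(z,P(m))$.
\end{enumerate}
The condition $p>P(m)$ in (iii) is what makes the next sum converge.

\begin{lem}\label{summable}
We have
\[
\sum_{b\in\cB(g,z)}\frac1b\ll(\log z)^{-1/5}+\frac{\log g\,\log z}{z}.
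\]
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{summable}]
The integers in (i) contribute $O(1/z)$, and those in (ii) are handled by (\ref{tail}). By Theorem \ref{few}, the integers in (iii) contribute
\begin{equation}\label{thirdtype}
\ll\sum_{m\geq1}\frac{\log(2gm)}{m\max(z,P(m))}.
\end{equation}
For $y\geq2$, Mertens' estimates give
\[
\sum_{P(m)\leq y}\frac1m\ll\log y,\qquad
\sum_{P(m)\leq y}\frac{\log m}{m}=\prod_{p\leq y}\left(1-\frac1p\right)^{-1}\sum_{p\leq y}\frac{\log p}{p-1}\ll(\log y)^2.
\]
We group the terms of (\ref{thirdtype}) by the integer $j\geq0$ for which $2^{j-1}z<\max(z,P(m))\leq2^jz$. This bounds (\ref{thirdtype}) by a constant times
\[
\sum_{j\geq0}\frac{\log g\,\log(2^jz)+\left(\log(2^jz)\right)^2}{2^jz}\ll\frac{\log g\,\log z+(\log z)^2}{z},
\]
which proves the lemma.
\end{proof}

\section{Layers whose degree is divisible by a high prime power}\label{analytic}

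We need a form of Rohrlich's theorem that is explicit in the set of ramified primes. The proof below follows his method of averaging over Galois conjugates \cite{Roh1}. It allows $n$ and $N$ to have common factors.

\begin{thm}\label{uniform}
There is a constant $C_1\geq1$, depending only on $E$, such that $n\notin\cZ$ whenever $n$ is divisible by a prime power $\ell^a>1$ with
\[
\ell^{a/\ell}\geq C_1\,\rad(n)^{10}.
\]
\end{thm}

We begin by estimating the error made in replacing $F(b/q)$ by a value in the upper half plane.

\begin{lem}\label{dual}
Let $y:=q^{-3/2}$ and $G(b):=F(b/q+iy)-F(b/q)$. For every $u$ prime to $q$,
\[
\sum_{b\in(\ZZ/q\ZZ)^\times}e\left(\frac{ub}{q}\right)G(b)\ll q^{4/5}.
\]
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{dual}]
Let $d$ be prime to $q$, and let $\gamma\in\SL_2(\ZZ)$ have bottom row $(q,d)$. Its upper left entry $\bar d$ is an inverse of $d$ modulo $q$. Write
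\[
(qw+d)^{-2}f(\gamma w)=\sum_{m\geq1}c_d(m)\,e(mw/N).
\]
This function depends only on the coset $\Gamma_0(N)\gamma$. Hence, for fixed $q$, the number $c_d(m)$ depends only on $d$ modulo $N$. Let $c(m)$ be the largest absolute value of the $m$-th coefficient over the finitely many cosets. Since $\mathrm{Im}(w)|f(w)|$ is bounded, Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{m\leq X}c(m)^2\ll X^2.
\end{equation}
We have $\gamma\left(-\frac dq+\frac{i}{q^2y}\right)=\frac{\bar d}{q}+iy$ and $q^2y=\sqrt q$. Changing variables in the integral defining $F$, we obtain
\[
G(\bar d)=N\sum_{m\geq1}\frac{c_d(m)}{m}\,e\left(-\frac{md}{qN}\right)e^{-2\pi m/(N\sqrt q)}.
\]

When $d$ runs over the classes modulo $qN$ prime to $q$, its inverse $\bar d$ runs $N$ times over $(\ZZ/q\ZZ)^\times$. The sum in the lemma is therefore
\[
\sum_{m\geq1}\frac{e^{-2\pi m/(N\sqrt q)}}{m}\sum_{\substack{d\bmod qN\\ (d,q)=1}}c_d(m)\,e\left(\frac{u\bar d}{q}-\frac{md}{qN}\right).
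\]
Extend $d\mapsto c_d(m)$ by zero to $\ZZ/N\ZZ$, and expand it in the characters $e(jd/N)$. The coefficients of this expansion are at most $c(m)$ in absolute value. The resulting sum
\[
\sum_{\substack{d\bmod qN\\ (d,q)=1}}e\left(\frac{u\bar d}{q}+\frac{(jq-m)d}{qN}\right)
\]
vanishes unless $N\mid jq-m$, as the substitution $d\mapsto d+q$ shows. In that case it is $N$ times a Kloosterman sum modulo $q$. Since $(u,q)=1$, the Weil--Estermann bound \cite{Est} shows that it is $O_\epsilon(q^{1/2+\epsilon})$. Finally, (\ref{parseval}) and the Cauchy--Schwarz inequality give
\[
\sum_{m\geq1}\frac{c(m)}{m}e^{-2\pi m/(N\sqrt q)}\ll q^{1/4}.
\]
The total is $O_\epsilon(q^{3/4+\epsilon})$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{uniform}]
Let $R:=\rad(n)$, $q:=q(n)$, $y:=q^{-3/2}$, and $\chi\in X_n$. Let $H\subset(\ZZ/q\ZZ)^\times$ be the kernel of $\chi^R$. It has index $n/R$, so $\#H\leq2R^2$ by (\ref{conductor}). The characters $\chi^k$, with $k$ modulo $n$ and $k\equiv1\pmod R$, belong to $X_n$. Their average equals $\chi$ on $H$ and vanishes elsewhere.

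Let $\mathcal L$ be the average of $L(E,\bar\chi^k,1)$ over these $k$. In (\ref{birch}), we write $F(b/q)=F(b/q+iy)-G(b)$. We expand the first term in its Fourier series. In the second, we use
\[
\frac{1}{\tau(\chi^k)}=\frac1q\sum_{b'\in(\ZZ/q\ZZ)^\times}\bar\chi^k(b')\,e\left(-\frac{b'}{q}\right).
\]
After averaging over $k$, we find that
\begin{equation}\label{average}
\mathcal L=\sum_{\substack{m\geq1\\ m\bmod q\in H}}\bar\chi(m)\frac{a_m}{m}e^{-2\pi my}
-\frac1q\sum_{h\in H}\chi(h)\sum_{b\in(\ZZ/q\ZZ)^\times}e\left(-\frac{\bar hb}{q}\right)G(b).
\end{equation}
By Lemma \ref{dual}, the second term is $O(R^2q^{-1/5})$. In the first sum, $m=1$ contributes $1+O(y)$.

Suppose that $m>1$ occurs in the first sum. The component $\chi_\ell$ of $\chi$ of $\ell$-power order satisfies $\chi_\ell^\ell(m)=1$, and the order of $\chi_\ell^\ell$ is divisible by $\ell^{a-1}$. Hence $\ell^a$ divides $m^{\ell-1}-1$ if $\ell$ is odd, and it divides $m^2-1$ if $\ell=2$. In both cases $m\geq m_0:=\ell^{a/\ell}$.

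Hasse's bound gives $a_m/m\ll m^{-7/15}$. In each class modulo $q$, we take out the least $m>1$ and compare the remaining terms with an integral. The terms with $m>1$ then contribute
\[
\ll R^2\left(m_0^{-7/15}+\frac1q\int_0^\infty t^{-7/15}e^{-2\pi ty}\,dt\right)\ll R^2\left(m_0^{-7/15}+q^{-1/5}\right).
\]
Since $m_0\leq q$, we conclude that $\mathcal L=1+O(R^2m_0^{-1/5})$. This is nonzero if $m_0\geq C_1R^{10}$ and $C_1$ is large enough.
\end{proof}

\section{Proofs of Theorem \ref{density} and Corollary \ref{points}}\label{proof1}

For $z\geq2$, let $n_z$ be the largest divisor of $n$ with $P(n_z)\leq z$, and put $\delta_z:=\prod_{p\leq z}(1-1/p)$.

\begin{proof}[\bf Proof of Theorem \ref{density}]
(1) Let $\cG$ be the set of integers with no divisor in $\cZ$, and let $\cG_z:=\{n\ |\ n_z\in\cG\}$. Then $\cG\subset\cG_z$. For each $m$ with $P(m)\leq z$, the integers with $n_z=m$ have density $\delta_z/m$, and they are multiples of $m$. As $\sum_{P(m)\leq z}1/m$ converges, the set $\cG_z$ has a natural density.

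Let $n\in\cG_z\setminus\cG$, and let $d$ be the least divisor of $n$ in $\cZ$. It does not divide $n_z$, so $p:=P(d)>z$. Write $d=mp^e$ with $P(m)<p$. By minimality, $m\notin\cZ$. Hence $e\geq2$, or $p\in\cA$, or $p\in\cD(m)$. In each case $n$ is a multiple of an element of $\cB(1,z)$. By Lemma \ref{summable}, the set $\cG_z\setminus\cG$ has upper density $O((\log z)^{-1/5})$. Letting $z\to\infty$, we see that $\cG$ has a natural density.

Since $L(E,1)\neq0$, every $n$ with $n_z=1$ belongs to $\cG_z$. For any $b$, the multiples $n$ of $b$ with $n_z=1$ have density at most $\delta_z/b$. So, for every $B$, the set of $n\notin\cG$ with $n_z=1$ has upper density at most
\[
\delta_z\sum_{\substack{b\in\cB(1,z)\\ b\leq B}}\frac1b+\sum_{\substack{b\in\cB(1,z)\\ b>B}}\frac1b.
\]
As $B\to\infty$, this tends to a limit which is $O(\delta_z(\log z)^{-1/5})$. This proves the assertion on the relative density. Choosing one large $z$ shows that the density of $\cG$ is positive.

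(2) Implied constants may now depend on $\ell$, and we may assume that $a$ is large. Put $z:=\exp(a^{5/6})$, so that $z>\ell$. We count the integers $k\leq x$ with $\ell^ak\in\cZ$ in two groups.

First, suppose that $\ell^ak_z\in\cZ$. Theorem \ref{uniform} gives $\ell^{a/\ell}<C_1(\ell k_z)^{10}$, and hence $\log k_z\gg a$. Since
\[
\sum_{k\leq x}\log k_z\leq x\sum_{p\leq z}\frac{\log p}{p-1}\ll x\log z,
\]
there are $O(xa^{-1}\log z)=O(xa^{-1/6})$ such integers $k$.

Next, suppose that $\ell^ak_z\notin\cZ$. We multiply $\ell^ak_z$ by the remaining prime power factors of $k$, in increasing order of the primes, and stop when the product first lies in $\cZ$. This yields a divisor $mp^e$ of $k$ with $p>\max(z,P(m))$ such that $\ell^am\notin\cZ$ and $\ell^amp^e\in\cZ$. Then $e\geq2$, or $p\in\cA$, or $p\in\cD(\ell^am)$. Thus $k$ is a multiple of an element of $\cB(\ell^a,z)$. By Lemma \ref{summable}, the number of such $k\leq x$ is
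\[
\ll x\left((\log z)^{-1/5}+\frac{a\log z}{z}\right)\ll xa^{-1/6}.
\]
The last assertion follows by fixing one large $a$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{points}]
Take $z\geq d_E$ so large that the relative lower density in Theorem \ref{density} (1) is positive. If $n_z=1$ and $L(E/K_n,1)\neq0$, then $E(K_n)=E(\QQ)$ by (\ref{nonew}), and the Tate--Shafarevich group is finite by Theorem \ref{kato} (1).
\end{proof}

\section{Rational prime divisors of algebraic $L$-values}\label{content}

The norm argument of Section \ref{congruence} bounds the relevant primes by a power of $m$. For Theorem \ref{tower}, we need a bound which is only logarithmic in $m$ when $\rad(m)$ is fixed. It comes from working in the group ring.

\begin{lem}\label{divisor}
Let $m\notin\cZ$ and $\psi\in X_m$. If $p$ is a prime with $\Lambda(\psi)\in p\ZZ[\zeta_m]$, then
\[
p\ll\rad(m)^2\log2m.
\]
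\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{divisor}]
Let $M:=q(m)$ and $\Gamma:=\Gal(K_m/\QQ)$. Write $\sigma_b$ for the image in $\Gamma$ of $b\in(\ZZ/M\ZZ)^\times$, and set
\[
\theta:=\sum_{b\in(\ZZ/M\ZZ)^\times}\left[\frac bM\right]\sigma_b\in\ZZ[\Gamma].
\]
Then $\psi(\theta)=\Lambda(\psi)$. Each coefficient of $\theta$ is a sum of $\varphi(M)/m\leq2\,\rad(m)$ modular symbols, so it is $O(\rad(m)\log2m)$ by (\ref{logbound}).

For each prime $\ell\mid m$, choose $g_\ell\in\Gamma$ of order $\ell$, and put $D:=\prod_{\ell\mid m}(1-g_\ell)$. A character of the cyclic group $\Gamma$ is nonzero at $D$ exactly when it is faithful. The map $\psi:\ZZ[\Gamma]\to\ZZ[\zeta_m]$ is surjective, so we can write $\theta=p\theta'+\kappa$ with $\theta',\kappa\in\ZZ[\Gamma]$ and $\psi(\kappa)=0$. By Galois conjugation, every faithful character vanishes at $\kappa$. Hence $D\kappa=0$, and $D\theta\in p\ZZ[\Gamma]$.

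On the other hand, $D\theta\neq0$ because $\psi(D)\Lambda(\psi)\neq0$. So some coefficient of $D\theta$ has absolute value at least $p$. The element $D$ is a signed sum of $\prod_{\ell\mid m}2\leq\rad(m)$ group elements, and thus the coefficients of $D\theta$ are $O(\rad(m)^2\log2m)$.
\end{proof}

\section{Proof of Theorem \ref{tower}}\label{proof2}

When a new prime is adjoined, Lemma \ref{divisor} handles the layers with small exponents at the earlier primes, and Theorem \ref{uniform} handles those with a large exponent. Assumption (a) makes the two ranges overlap.

\begin{proof}[\bf Proof of Theorem \ref{tower}]
By induction on $k$, it suffices to prove the following statement. Let $p:=p_k$ and $R:=R_k$, and let $m\notin\cZ$ be an integer with $\rad(m)\mid R$. Then $mp^e\notin\cZ$ for every $e\geq1$.

We may take $C>2$. By (a), we have $p\nmid m$ and $\rad(mp^e)\leq Rp\leq p^2$. If some prime power $\ell^a>1$ dividing $m$ satisfies $\ell^{a/\ell}\geq C_1p^{20}$, then $mp^e\notin\cZ$ by Theorem \ref{uniform}. Otherwise,
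\[
\log m\leq\sum_{\ell\mid R}\ell\,\log(C_1p^{20})\ll R\log p.
\]
In this case, if $\psi\in X_m$ and $\Lambda(\psi)\in p\ZZ[\zeta_m]$, then Lemma \ref{divisor} gives
\[
p\ll R^3\log p\leq p^{3/4}\log p.
\]
This is impossible when $C$ is large enough. Since $p$ is unramified in $\ZZ[\zeta_m]$, there is therefore a prime ideal $\mathfrak p$ above $p$ with $\Lambda(\psi)\notin\mathfrak p$.

We have $a_p\notin\mathfrak p$ because $p$ is ordinary. If $a_p$ were congruent to $\psi(p)$ or $\bar\psi(p)$ modulo $\mathfrak p$, then the order of $a_p$ modulo $p$ would divide $m$, contrary to (b). Lemma \ref{cong} now shows that $mp^e\notin\cZ$.

Next, we show that the sequence can always be continued. The ordinary primes have density $1$ by Theorem \ref{kato} (3) if $E$ has no complex multiplication, and density $1/2$ by Deuring's criterion otherwise. It is enough to check that, for fixed $R$, the ordinary primes which fail (b) have density zero. Let $j\geq1$. The primes with $p\equiv1\pmod{\ell^{j+1}}$ for some prime $\ell\mid R$ have density at most $\sum_{\ell\mid R}\ell^{-j}$. If any other ordinary prime $p$ fails (b), then the order of $a_p$ divides $R^j$. These primes have density zero by Lemma \ref{smallorder}. Letting $j\to\infty$ proves the claim.

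Finally, suppose that $L(E,1)\neq0$ and that $S_0$ is empty. Then no integer composed of primes in $S$ belongs to $\cZ$, and so $L(E/K_n,1)\neq0$ for every layer $K_n\subset K_S$. We may take $C>d_E$. By (\ref{nonew}), we have $E(K_n)=E(\QQ)$ for all these layers, and hence $E(K_S)=E(\QQ)$.
\end{proof}

\end{document}
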